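\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{\normalsize\textbf{Displacing the Zero Section without Fibering over the Circle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
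Sikorav proved that the Novikov homology of a closed manifold $N$ vanishes whenever a symplectic isotopy moves the zero section of $T^*N$ off itself.
His question of whether such a manifold must fiber over the circle has remained open.
We answer it in the negative in every dimension $n\geq 5$.

We also prove that, stably, Novikov homology is the only obstruction: it vanishes for a class $\xi\in H^1(N;\RR)$ if and only if the zero section of $T^*(N\times S^d)$ can be displaced with flux $\xi$ for large odd $d$.
Both results come from cobordisms which are not cylinders, although their chain complexes are those of cylinders.
\end{abstract}

\section{Introduction}

\subsection*{Fibering over the Circle...}
A closed manifold $N$ fibers over the circle exactly when it carries a closed one-form without zeros \cite{Tis70}.
To look for such a form in an integral class $\xi$, one cuts $N$ open along a hypersurface dual to $\xi$ and tries to turn the resulting cobordism into a cylinder.
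The handles of this cobordism generate the Novikov complex, so the Novikov homology $H_\bullet(N;\xi)$ has to vanish.

This is not enough.
In dimension at least six, Farrell \cite{Far71} and Latour \cite{Lat94} identified two further conditions.
One is the vanishing of a Whitehead torsion.
The other is a finiteness condition on the fundamental group, which for rational $\xi$ asks that the kernel of $\xi:\pi_1(N)\to\RR$ be finitely presented.
Using the groups of Bestvina and Brady \cite{BB97}, Damian \cite{Dam00} showed that the last condition does not follow from the others.

\subsection*{... and Lagrangian Displacement}
The graph of a closed one-form without zeros is a Lagrangian submanifold of $T^*N$ which misses the zero section, and it is reached from the zero section by a symplectic isotopy.
Sikorav asked whether fibering is the only source of such a displacement.

\begin{question*}[\cite{Sik86}]
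Suppose that a symplectic isotopy of $T^*N$ moves the zero section off itself. Does $N$ fiber over the circle?
\end{question*}

A displacement with flux $\xi$ forces $H_\bullet(N;\xi)=0$ \cite{Sik86,Sik87b}.
This gives a positive answer in dimension three, by Stallings' theorem \cite{Sta62} and geometrization, and in dimension at least six when $\pi_1(N)=\ZZ$, by \cite{BL66}.
The argument uses generating functions \cite{LS85}, which see Morse theory only after a quadratic form has been added.
Stable and unstable Morse theory are known to differ \cite{EG98,Dam02}.
That alone does not produce a displacement, because modifying a generating function need not move its Lagrangian through embedded Lagrangians.
The Morse-number form of the Arnold conjecture was recently disproved \cite{Ope26}; that example concerns Hamiltonian fixed points on a closed symplectic manifold.

Our approach has a parallel in Hicks' study \cite{Hic19} of Haug's mutation cobordism \cite{Hau20}.
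That cobordism has handles which Morse theory cannot cancel.
Its Floer complex is nevertheless a mapping cocylinder, by way of a homotopy which loses a bounded amount of energy.
Its two ends are the two resolutions of a single Lagrangian crossing.
We study the cobordism obtained by cutting $N$ open.
A contraction of the Novikov complex is a homotopy with bounded energy loss, and we realize it geometrically after adding a quadratic form.
We then dispose of the quadratic form by using that a Lagrangian crossing has no preferred side.

\subsection{Results}
The first result answers Sikorav's question.

\begin{theorem*}[Restatement of Theorem \ref{thm:examples}]
For every $n\geq 5$ there is a closed connected $n$-manifold $N$ which does not fiber over the circle, although a symplectic isotopy of $T^*N$ moves the zero section off itself.
\end{theorem*}

The second result says what takes the place of fibering.
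It is a converse to Sikorav's theorem after multiplication by a sphere, and it holds for all real classes and all fundamental groups.

\begin{theorem*}[Paraphrasing Theorem \ref{thm:stable}]
Let $N$ be a closed connected $n$-manifold, let $\xi\in H^1(N;\RR)$, and let $d\geq 2n+7$ be odd.
The zero section of $T^*(N\times S^d)$ can be displaced by a symplectic isotopy with flux $\xi$ if and only if $H_\bullet(N;\xi)=0$.
\end{theorem*}

The sphere does not change the fundamental group.
So the finiteness condition of Farrell and Latour still obstructs fibering $N\times S^d$, while it plays no role in displacement.
We do not settle Sikorav's question in dimension four, and we do not characterize the displaceable classes on $N$ itself.

\subsection{Structure of the paper}
Section \ref{sec:background} sets up displacement for one-forms on open manifolds and recalls Sikorav's obstruction.
Section \ref{sec:toy} treats a toy model, in which handles cancel in the cotangent bundle although they do not cancel in the base.
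Section \ref{sec:stable} proves the converse to Sikorav's theorem in three steps.
\begin{itemize}
\item Section \ref{sub:push} turns a contraction of the Novikov complex into a homotopy of $N\times\RR^3$.
\item Section \ref{sub:loop} turns this homotopy into a form without zeros on $N\times S^1\times\RR^m$.
\item Section \ref{sub:implant} implants this local model in $T^*(N\times S^d)$.
\end{itemize}
Section \ref{sec:examples} implants the toy model in a mapping torus and obtains the counterexamples. It does not depend on Section \ref{sec:stable}.
Two topological lemmas are proved in Appendices \ref{app:hurewicz} and \ref{app:thickening}.

\subsection{Notation}
\begin{itemize}
\item Manifolds are smooth, and corners are rounded without comment. The manifold $N$ is closed and connected of dimension $n$, with universal cover $\tN$ and fundamental group $\pi$.
\item We write $\alpha$ for a closed one-form on $N$, $\xi$ for its class, and $f:\tN\to\RR$ for a primitive. Thus $f(\gamma y)=f(y)+\xi(\gamma)$ for $\gamma\in\pi$.
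\item Forms, classes and functions keep their names when pulled back to a product.
\item The graph of a one-form $\beta$ on $Y$ is $\gr(\beta)\subset T^*Y$.
\end{itemize}

\subsection{Acknowledgements}
We take from \cite{Hic19} the theme of handles which cancel only algebraically and the language of energy loss, but we use none of its theorems and no holomorphic curves.
Several other ingredients are adapted from known ones.
Detecting Novikov acyclicity by maps which raise a valuation goes back to \cite{Sik87b,BR88}.
Obtaining a nonsingular form from a drift is in the spirit of \cite{Sch57}, and the auxiliary circle plays the role that it has in \cite{Mat65}.
The semidirect products of Section \ref{sub:groups} appear in \cite{LN03}.
The two appendices give versions of the Hurewicz theorem of \cite{MU74} and of the stable diffeomorphism arguments of \cite{Kre99}.

\section{Background}\label{sec:background}

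\subsection{Displaceable one-forms}
\begin{definition}
Let $\beta$ be a closed one-form on a manifold $Y$ without boundary, not necessarily compact.
\begin{itemize}
\item It is \emph{removable} if $\beta+dk$ has no zeros for some compactly supported function $k$.
\item It is \emph{displaceable} if a compactly supported Hamiltonian isotopy of $T^*Y$ takes $\gr(\beta)$ to a Lagrangian disjoint from the zero section. A compact subset of $Y$ over which such an isotopy is supported is called a \emph{support} for $\beta$.
\end{itemize}
\end{definition}
A support contains every zero of $\beta$.

\begin{claim}\label{claim:local}
\begin{enumerate}
\item If $k$ is compactly supported and $\beta+dk$ is displaceable, then so is $\beta$. In particular, removable forms are displaceable.
\item If $\beta$ is displaceable with support $S$, then $\beta$ and $-\beta$ are displaceable on every open neighborhood of $S$.
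\item If the zeros of $\beta$ are covered by finitely many disjoint open sets, on each of which $\beta$ is displaceable, then $\beta$ is displaceable.
\end{enumerate}
\end{claim}
\begin{proof}
Fiberwise translation by $t\,dk$ is a Hamiltonian flow.
Cut off its Hamiltonian away from the compact set swept out by the part of $\gr(\beta)$ over the support of $k$. This proves (1).
For (2), restrict the isotopy, and conjugate it by fiberwise multiplication by $-1$.
For (3), extend the Hamiltonians by zero and add them.
\end{proof}

On the closed manifold $N$, displaceability therefore depends only on the class $\xi$.
It is equivalent to the condition in Sikorav's question.
In one direction, translate the zero section by $t\alpha$ and then apply the Hamiltonian isotopy.
In the other, let $\psi_t$ be a symplectic isotopy, and choose a smooth family of closed forms $\alpha_t$, with $\alpha_0=0$, representing the pullback of the Liouville form by $\psi_t|_N$.
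Translating $\psi_t(N)$ by $-\alpha_t$ gives an exact Lagrangian isotopy, which is generated by a compactly supported Hamiltonian.
Hence $\psi_1(N)$ is Hamiltonian isotopic to $\gr(\alpha_1)$.
We call $[\alpha_1]$ the \emph{flux} of the isotopy.

\subsection{Novikov homology and energy loss}\label{sub:novikov}
Triangulate $N$, and let $C_\bullet$ be the integral simplicial chain complex of $\tN$.
For a closed simplex $\sigma$ put $\nu(\sigma)=\min_\sigma f$.
The simplices with $\nu\geq c$ form a subcomplex $\tN_c$.
Let $\omega$ be the largest oscillation of $f$ on a simplex.

The Novikov ring $\Lambda$ consists of the formal sums $\sum n_\gamma\gamma$, with $n_\gamma\in\ZZ$ and $\gamma\in\pi$, which for each $c$ have finitely many nonzero terms with $\xi(\gamma)<c$.
The \emph{Novikov homology} $H_\bullet(N;\xi)$ is the homology of $\widehat C_\bullet=\Lambda\otimes_{\ZZ\pi}C_\bullet$.
Elements of $\widehat C_\bullet$ are sums of simplices with finitely many terms below each value of $\nu$, and we extend $\nu$ to them by taking the minimum.
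A $\Lambda$-linear endomorphism $T$ has an \emph{order}
\[
\ord T=\inf_{z\neq0}\big(\nu(Tz)-\nu(z)\big).
\]
Since there are finitely many orbits of simplices, $\ord T>-\infty$. The differential has nonnegative order.

\begin{claim}\label{claim:loss}
If $H_\bullet(N;\xi)=0$, there is a constant $E\geq 0$ such that $H_\bullet(\tN,\tN_{c+E})\to H_\bullet(\tN,\tN_c)$ is zero for all $c$.
\end{claim}
\begin{proof}
A bounded acyclic complex of free modules is contractible, so there is a $\Lambda$-linear map $h$ with $\partial h+h\partial=\id$.
Choose $E\geq 0$ with $\ord h\geq -E$.
Let $z$ be a finite chain with $\nu(\partial z)\geq c+E$.
Write $hz=b+b'$, where $b$ is finite and $\nu(b')\geq c$.
Then the finite chain $z-\partial b=\partial b'+h\partial z$ has $\nu\geq c$.
\end{proof}
In the language of \cite{Hic19}, $h$ is a weakly filtered homotopy with energy loss $E$.

To compare chains with maps, we use the spaces
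\begin{equation}\label{eq:X}
X=\tN\times D^k,\qquad \partial X=\tN\times\partial D^k,\qquad X_c=\partial X\cup(\tN_c\times D^k).
\end{equation}
The space $X$ is obtained from $\partial X$ by attaching the cells $\sigma\times D^k$.
The cellular chain complex of $(X,\partial X)$ is $C_\bullet$ shifted by $k$, and $\gamma X_c=X_{c+\xi(\gamma)}$.

\begin{definition}
Let $h_t$ be a homotopy of a product of $N$ with another space, starting at the identity.
Its \emph{drift} at a point $y$ is the integral $\dr(y)$ of $\alpha$ along the path $t\mapsto h_t(y)$.
\end{definition}
If $\tilde h_t$ is the lift starting at the identity, then $f\circ\tilde h_1=f+\dr$.

\subsection{Sikorav's obstruction}
We recall the proof of the following result, since Section \ref{sec:stable} runs it backwards.

\begin{prop}[\cite{Sik86,Sik87b}]\label{prop:sikorav}
If $\alpha$ is displaceable, then $H_\bullet(N;\xi)=0$.
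\end{prop}
\begin{proof}
Let $\phi(\gr\alpha)$ miss the zero section.
By \cite{LS85,Sik87a}, the Lagrangian $\phi^{-1}(N)$ has a generating function $S:N\times\RR^m\to\RR$ which equals a nondegenerate quadratic form outside a compact set.
The zeros of $\beta=\alpha-dS$ correspond to the points of $\gr(\alpha)\cap\phi^{-1}(N)$, so there are none.

Choose linear coordinates $(v,w)\in\RR^k\times\RR^l$ and a box $B=N\times D^k\times D^l$ such that $-S=|v|^2-|w|^2$ near $\partial B$.
For a product metric, the vector field dual to $\beta$ points out of $B$ along $B^-=N\times\partial D^k\times D^l$, and into $B$ along the other face.
Follow its flow for time $T$, stopping each trajectory when it reaches $B^-$.
This is a homotopy of $B$ which fixes $B^-$.
A point which has not reached $B^-$ has drift at least $T\min_B|\beta|^2-2\max_B|S|$, which exceeds $1+\omega$ for large $T$.

Restrict to $w=0$, forget the $w$ coordinate of the image, and lift.
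We obtain an equivariant homotopy of $X$, fixing $\partial X$, from the identity to a map which sends each cell $\sigma\times D^k$ into $X_{\nu(\sigma)+1}$.
Cellular approximation within these subcomplexes gives an equivariant chain map $\eta$ homotopic to the identity, with $\ord\eta\geq1$.
On $\widehat C_\bullet$ the map $\id-\eta$ is null-homotopic and has the inverse $\sum_{j\geq0}\eta^j$.
So $\widehat C_\bullet$ is acyclic.
\end{proof}

\section{Toy model: displacement from a contractible manifold}\label{sec:toy}

\subsection{The two sides of a crossing}
Removability of $\beta+dQ$ can depend on the signature of the quadratic form $Q$. Displaceability cannot.

\begin{prop}\label{prop:switch}
Let $\beta$ be a closed one-form on $Y$, and let $Q,Q'$ be nondegenerate quadratic forms on $\RR^m$.
If $\beta+dQ$ is displaceable on $Y\times\RR^m$, then so is $\beta+dQ'$.
\end{prop}
\begin{proof}
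The Lagrangian subspaces $\gr(dQ)$ and $\gr(dQ')$ of $T^*\RR^m$ are transverse to the zero section.
The linear symplectic group is transitive on ordered pairs of transverse Lagrangian subspaces.
So some linear symplectomorphism $\Theta$ preserves the zero section and takes $\gr(dQ)$ to $\gr(dQ')$.
The map $\id\times\Theta$ of $T^*Y\times T^*\RR^m$ preserves the zero section and takes $\gr(\beta+dQ)$ to $\gr(\beta+dQ')$.
Conjugate the displacing isotopy by it.
\end{proof}

For $Q=x^2$ and $Q'=-x^2$, the map $\Theta$ is the shear $(x,p)\mapsto(x-p,p)$.
It does not preserve the cotangent fibers, so the displaced Lagrangian need not be a graph.

\subsection{Handles which cancel only in the cotangent bundle}\label{sub:mazur}
The Brieskorn sphere $\Sigma_0=\Sigma(2,5,7)$ bounds a contractible four-manifold $M_0$ such that $M_0\times[-1,1]$ is diffeomorphic to $D^5$ \cite{Maz61,AK79}.
Write $\Sigma_0=\Sigma_0^\circ\cup D^3$, where $\Sigma_0^\circ$ is the complement of an open ball.
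Fix $n\geq5$ and put
\[
M=(M_0\times S^{n-5})\cup_{D^3\times S^{n-5}}(D^3\times D^{n-4}),\qquad
\Sigma=\partial M=\partial(\Sigma_0^\circ\times D^{n-4}).
\]
When $n=5$, $M$ consists of two copies of $M_0$ joined by a one-handle.
For every $n\geq 5$ the manifold $\Sigma$ is connected and contains a copy of $\Sigma_0^\circ$.

\begin{claim}\label{claim:ball}
$M\times[-1,1]$ is diffeomorphic to $D^n$. In particular $M$ is contractible.
\end{claim}
\begin{proof}
The product is $(D^5\times S^{n-5})\cup(D^4\times D^{n-4})$, glued along $D^4\times S^{n-5}$ for an embedded disk $D^4\subset\partial D^5$.
By the disk theorem we may take this disk to be standard, and then the union is a ball.
\end{proof}

Let $\widehat M=M\cup(\Sigma\times[0,\infty))$.
Choose a smooth function $g:\widehat M\to[0,\infty)$ and a constant $T>2$ with the following properties:
\begin{itemize}
\item $\{g\leq2\}$ is a coordinate ball with center $p$, on which $g(y)=|y|^2$;
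\item $M=\{g\leq T\}$, and $g=T+t$ on the end $\Sigma\times[0,\infty)$.
\end{itemize}
Put $U=\widehat M\setminus\{p\}$.
The function $g|_U$ presents a cobordism from a sphere to $\Sigma$ which has the homology of a cylinder, but is not a cylinder.

\begin{prop}\label{prop:toy}
On $U\times\RR$ the form $d(g+x^2)$ is removable. Consequently $d(g-x^2)$ is displaceable.
\end{prop}
\begin{proof}
Let $F=g+x^2$ on $\widehat M\times\RR$, and let $W=\{1\leq F\leq T+1\}$.
Every critical point of $F$ other than $(p,0)$ lies in the interior of $W$.
The set $\{F\leq T+1\}$ is a copy of $M\times[-1,1]$, hence a ball, and $\{F\leq1\}$ is a smaller ball inside it.
By the disk theorem $W\cong S^{n-1}\times[0,1]$.
So there is a function $F_1:W\to[1,T+1]$ without critical points which equals $F$ near $\partial W$.

We must arrange that $F_1=F$ also near the axis $\{p\}\times\RR$.
The axis meets $W$ in two arcs $a_\pm$, which we parametrize by $F$.
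The levels of $F_1$ are connected, so there are disjoint embedded arcs $b_\pm$, parametrized by $F_1$, which agree with $a_\pm$ near their endpoints.
Since $W$ is simply connected of dimension at least five, an isotopy fixed near $\partial W$ takes the parametrized arcs $a_\pm$ to $b_\pm$.
After pulling back $F_1$, we may assume that $F_1=F$ along $a_\pm$.

For small $r$, both $\partial_xF$ and $\partial_xF_1$ have the sign of $x\neq0$ on $W\cap\{|y|<r\}$.
Take a cutoff function $0\leq\chi(y)\leq 1$ which is supported in $\{|y|<r\}$ and equals $1$ near $p$.
Then $F_2=(1-\chi)F_1+\chi F$ has no critical points on $W$, and $F_2-F$ has compact support in the interior of $W$ minus the axis.
This proves the first statement.
The second follows from Claim \ref{claim:local}(1) and Proposition \ref{prop:switch}.
\end{proof}

\section{Algebraic cylinders and displacement}\label{sec:stable}

\subsection{Statement}
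\begin{theorem}\label{thm:stable}
For $\xi\in H^1(N;\RR)$ the following are equivalent:
\begin{enumerate}
\item $H_\bullet(N;\xi)=0$;
\item $\xi$ is displaceable on $N\times S^d$ for every odd $d\geq2n+7$;
\item $\xi$ is displaceable on $N\times S^d$ for some $d\geq2$.
\end{enumerate}
\end{theorem}
Clearly (2) implies (3).
For $d\geq2$ we have $H_\bullet(N\times S^d;\xi)=H_\bullet(N;\xi)\oplus H_{\bullet-d}(N;\xi)$, so (3) implies (1) by Proposition \ref{prop:sikorav}.
The rest of this section proves that (1) implies (2).

\subsection{Realizing the contraction}\label{sub:push}
In general there is no homotopy of $N$ itself with everywhere positive drift.
We ask for less, by allowing points to escape in three extra directions.

\begin{definition}
Write $v$ for the $\RR^3$ coordinate on $N\times\RR^3$.
A \emph{push} is a smooth homotopy $h_t$ of $N\times\RR^3$, equal to the identity for $t=0$ and outside a compact set, such that
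\[
\max\big(\dr,\,|v\circ h_1|\big)>0\quad\text{everywhere.}
\]
\end{definition}

\begin{prop}\label{prop:push}
If $H_\bullet(N;\xi)=0$, then a push exists.
\end{prop}
\begin{proof}
Take $k=3$ in \eqref{eq:X}.
Then $X$ is simply connected.
Each pair $(X,X_c)$ is $2$-connected, since the cells $\sigma\times D^3$ have dimension at least three.
By Claim \ref{claim:loss}, the maps $H_\bullet(X,X_{c+E})\to H_\bullet(X,X_c)$ vanish.
Lemma \ref{lem:hurewicz} gives a constant $E'\geq 0$ such that, for all $c$ and all $i\leq n+3$, every map $(D^i,\partial D^i)\to(X,X_{c+E'})$ is homotopic relative to the boundary to a map into $X_c$.

Put $a_q=\omega+1+(n-q)E'$.
By induction on $q$, we deform the identity of $X$, equivariantly and relative to $\partial X$, to a map which sends $\sigma\times D^3$ into $X_{\nu(\sigma)+a_q}$ for each $q$-simplex $\sigma$.
Suppose that this has been achieved in dimensions below $q$.
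A face of $\sigma$ has valuation at least $\nu(\sigma)$, so the boundary of the cell $\sigma\times D^3$ is sent into $X_{\nu(\sigma)+a_q+E'}$.
We may therefore deform the cell, relative to its boundary, into $X_{\nu(\sigma)+a_q}$.
Do this for one simplex in each $\pi$-orbit, translate by $\pi$, and extend over the higher cells by the homotopy extension property of $N\times D^3$.

The resulting homotopy descends to $N\times D^3$ and extends by the identity to $N\times\RR^3$.
Suppose that a point of $\sigma\times D^3$ ends at $v=0$.
Then it ends outside $\partial X$, hence over $\tN_{\nu(\sigma)+\omega+1}$, and so its drift is at least $1$.
The inequality defining a push therefore holds.
By compactness it survives a smooth approximation.
\end{proof}

\subsection{Removing the zeros}\label{sub:loop}
\begin{prop}\label{prop:loop}
Suppose that a push exists, and let $m\geq2n+6$.
There is a nondegenerate quadratic form $Q$ on $\RR^m$ such that $\alpha+dQ$ is removable on $N\times S^1\times\RR^m$.
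\end{prop}
\begin{proof}
Put $l=m-3$ and $Y=N\times\RR^3\times\RR^l$, with coordinates $(y,v,w)$.

\emph{Step 1: from a homotopy to an isotopy.}
Since $l\geq2n+3$, there is an embedding $j:N\times\RR^3\to\RR^l$.
Let $P$ be the product of $N$ with a closed ball, so large that each $h_t$ maps $P$ into itself and is the identity outside $P$.
Let $\chi$ be a compactly supported function on $N\times\RR^3$ which equals $1$ near $P$.
Consider the two families of maps $N\times\RR^3\to Y$ given by
\[
z\mapsto\big(z,\,t\chi(z)j(z)\big)\qquad\text{and}\qquad z\mapsto\big(h_t(z),\,\chi(z)j(z)\big),\qquad 0\leq t\leq1.
\]
The first consists of graphs.
In the second, the last component is an embedding near $P$, the first component is the identity off $P$, and the images of $P$ and of its complement are disjoint.
So the concatenation is a compactly supported isotopy of proper embeddings.
Extend it to a compactly supported isotopy $\Psi_t$ of $Y$, $0\leq t\leq 1$, starting at the identity.

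From now on $\dr$ denotes the drift of $\Psi_t$, and we write $\Psi_1(y,v,w)=(y',v',w')$.
Choose $\rho\geq1$ so that $\Psi_t$ is supported in the box $\{|v|\leq\rho,\ |w|\leq\rho\}$, and choose $D$ with $|\dr|\leq D$.
The function $\max(\dr,|v'|,|w|)$ is positive where $w=0$ because $h_t$ is a push, and so it is positive everywhere.
It is at least $1$ outside the box.
Hence there is $0<\delta\leq1$ with
\begin{equation}\label{eq:delta}
\max(\dr,|v'|,|w|)\geq\delta\quad\text{on } Y.
\end{equation}

\emph{Step 2: an inequality.}
Put $\epsilon=\delta/(4\rho^2)$ and $K=(D+\delta)/\delta^2$.
On the universal cover $\widetilde Y$ define
\[
u_0=f+\epsilon|v|^2-K|w|^2,\qquad u_1=f+K|v|^2-\epsilon|w|^2 .
\]
Let $\widetilde\Psi_t$ be the lift of $\Psi_t$ starting at the identity. We claim that
\begin{equation}\label{eq:gain}
u_1\circ\widetilde\Psi_1-u_0=\dr+K(|v'|^2+|w|^2)-\epsilon(|v|^2+|w'|^2)\geq\delta/2 .
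\end{equation}
Outside the box this quantity is $(K-\epsilon)(|v|^2+|w|^2)\geq3/4$.
The box is invariant, so inside it the subtracted term is at most $2\epsilon\rho^2=\delta/2$.
By \eqref{eq:delta}, either $\dr\geq\delta$, or the first two terms add up to at least $-D+K\delta^2=\delta$.
This proves \eqref{eq:gain}.

\emph{Step 3: a loop of functions.}
Let $s:[0,1]\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ near $1$.
Choose an open interval $J\subset(0,1)$ on which $s'\geq1$.
For $t\in S^1=\RR/3\ZZ$ define functions on $\widetilde Y$ by
\[
G_t=\begin{cases}
(1-s(t))\,u_0+s(t)\,u_1\circ\widetilde\Psi_1 & 0\leq t\leq1,\\
u_1\circ\widetilde\Psi_{1-s(t-1)} & 1\leq t\leq2,\\
(1-s(t-2))\,u_1+s(t-2)\,u_0 & 2\leq t\leq3.
\end{cases}
\]
We examine $\partial_tG$ at a critical point of $G_t$.
\begin{itemize}
\item On the first interval, $\partial_tG\geq s'(t)\delta/2$ by \eqref{eq:gain}.
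\item On the second, $du_1$ vanishes at the image point, so $\partial_tG=0$.
\item On the third, a critical point has $v=w=0$, so again $\partial_tG=0$.
\end{itemize}
Choose $c:S^1\to\RR$ with $c'>0$ outside $J$ and $|c'|<\delta/2$ everywhere.
Then $\partial_t(G+c)>0$ at every critical point of every $G_t$.
So $G+c$ has no critical points on $\widetilde Y\times S^1$.

\emph{Step 4: behavior at infinity.}
The difference $G_t-f$ is $\pi$-invariant.
Outside the box it equals $a(t)|v|^2-b(t)|w|^2$ for smooth positive functions $a,b$ on $S^1$.
Use $x=(\sqrt{a(t)}\,v,\sqrt{b(t)}\,w)\in\RR^m$ as the new fiber coordinate.
Then $d(G+c)$ descends to a form
\[
\alpha+dQ+dk+dc
\]
without zeros on $N\times S^1\times\RR^m$, where $k$ has compact support and $Q$ is the standard form of signature $(3,l)$.

Finally, choose a compactly supported function $\chi_1(x)$ which equals $1$ on a large ball containing the support of $k$, and which satisfies $\max|c|\cdot|d\chi_1|<|dQ|$ outside that ball.
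The form $\alpha+dQ+d(k+\chi_1c)$ is unchanged over the ball, and its $dx$ component is nonzero elsewhere.
So it has no zeros.
\end{proof}

\subsection{Implanting the local model}\label{sub:implant}
Assume that $H_\bullet(N;\xi)=0$, and let $d=2a+1\geq2n+7$.
Apply Propositions \ref{prop:push} and \ref{prop:loop} with $m=2a$, followed by Proposition \ref{prop:switch}.
We find that $\alpha+dQ$ is displaceable on $N\times S^1\times\RR^{2a}$ for \emph{every} nondegenerate $Q$.

On the unit sphere $S^d\subset\CC^{a+1}$ consider the function $\mu=\sum_{j=0}^aj|z_j|^2$.
Its critical set consists of the $a+1$ coordinate circles.
These have the disjoint neighborhoods $O_j=\{|z_j|^2>1/2\}$.
For $R>0$, use the coordinates $\arg z_j$ and $x=(Rz_i)_{i\neq j}$ to identify $O_j$ with $S^1\times\{|x|^2<R^2/2\}$.
In these coordinates
\[
\alpha+R^2d\mu=\alpha+dQ_j,\qquad Q_j(x)=\sum_{i\neq j}(i-j)|x_i|^2 .
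\]
The forms $Q_j$ are nondegenerate and independent of $R$.
Take $R$ so large that $N\times O_j$ contains a support for $\alpha+dQ_j$, for each $j$.
All zeros of $\alpha+R^2d\mu$ lie over the critical circles.
By parts (2) and (3) of Claim \ref{claim:local}, this form is displaceable on $N\times S^d$.
Its class is $\xi$, which proves Theorem \ref{thm:stable}. \qed

\section{Examples: displacement without fibration}\label{sec:examples}

We start with a mapping torus and replace a neighborhood of a codimension two submanifold by two copies of the toy model.
The replacement keeps the class displaceable, but it kills a finite subgroup of the fundamental group, and this destroys every fibration.

\subsection{The fundamental group}\label{sub:groups}
For a finite flag complex $\Delta$, the right-angled Artin group $R_\Delta$ has one generator for each vertex, and two generators commute when they span an edge.
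We use the following theorem.
It was proved in \cite{BB97} when every vertex is sent to $1$, and the general case is contained in the main theorems of \cite{MMV98} and \cite{BG99}.

\begin{theorem}[\cite{BB97,MMV98,BG99}]\label{thm:bb}
Let $\Delta$ be a nonempty finite flag complex, and let $\chi:R_\Delta\to\ZZ$ be a homomorphism which is nonzero on every vertex.
Then $\ker\chi$ is finitely presented if and only if $\Delta$ is connected and simply connected.
\end{theorem}

The group $\pi_1(\Sigma_0)$ maps onto the $(2,5,7)$ triangle group, which is an infinite, residually finite Fuchsian group.
Fix a surjection from $\pi_1(\Sigma_0)$ onto a nontrivial finite group $A$.
Let $\Delta$ be a finite connected flag complex with $\pi_1(\Delta)=A$; any finite simplicial complex with this fundamental group becomes flag after barycentric subdivision.
The universal cover $\widetilde\Delta$ is again a finite flag complex, and $A$ permutes its vertices.
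Put
\[
\Gamma=R_{\widetilde\Delta}\rtimes A .
\]
Let $G$ be the kernel of the homomorphism $\Gamma\to\ZZ$ which sends every vertex to $1$ and $A$ to $0$.

\begin{claim}\label{claim:groups}
The group $G$ is finitely presented and contains $A$.
We have $\Gamma=G\rtimes_\varphi\ZZ$ for an automorphism $\varphi$ of $G$, and $\Gamma/\ncl{A}\cong R_\Delta$.
\end{claim}
\begin{proof}
The subgroup $G\cap R_{\widetilde\Delta}$ has finite index in $G$, and it is finitely presented by Theorem \ref{thm:bb}.
For $\varphi$ take conjugation by a vertex.
Killing $A$ identifies the vertices in each $A$-orbit, and leaves one commutation relation for each edge of $\Delta$.
\end{proof}

\subsection{The block}\label{sub:block}
Fix $n\geq5$, and keep the notation of Section \ref{sub:mazur}.
By Proposition \ref{prop:toy}, the form $d(g-x^2)$ has a support in $U\times\RR$.
Choose $0<\delta<1$ and $K>T$ so that this support lies in
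\[
O=\{(y,x)\;:\;\delta<g(y)<K,\ x^2<K\}.
\]
Let $\psi:[0,\infty)\to\RR$ be smooth with $\psi'>0$, $\psi(0)=-1$, and $\psi(t)=t+K+1$ for $t\geq\delta$.
Put $R^2=2K+2$ and define
\[
B=\{(y,s,x)\in\widehat M\times\RR^2\;:\;s^2+x^2=\psi(g(y))\leq R^2\}.
\]
Zero is a regular value of $\psi\circ g$, so $B$ is a compact $n$-manifold with boundary.
Near $\partial B$ the point $y$ lies in the end $\Sigma\times[0,\infty)$, and its second coordinate is determined by $s^2+x^2$.
This identifies a collar of $\partial B$ with a collar of the boundary of $\Sigma\times D_R$, where $D_R=\{s^2+x^2\leq R^2\}$.

Let $\lambda$ be an odd diffeomorphism of $\RR$ with $\lambda(s)=s^2$ for $s\geq1$.
Put $\tau=\lambda(s)$, viewed as a function both on $B$ and on $\Sigma\times D_R$.

\begin{claim}\label{claim:block}
The block $B$ is simply connected, and $d\tau$ is displaceable on its interior.
\end{claim}
\begin{proof}
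The projection to $\widehat M$ has image a copy $M^\circ$ of $M$ with an open ball removed.
Its fibers are circles, which collapse to points over the boundary of that ball.
So $B\cong(M^\circ\times S^1)\cup(S^{n-2}\times D^2)$.
Since $M^\circ$ is simply connected, so is $B$.

The two maps
\[
\iota_\pm(y,x)=\Big(y,\ \pm\sqrt{g(y)+K+1-x^2},\ x\Big)
\]
embed $O$ in the interior of $B$, with disjoint open images on which $|s|>1$.
Hence $\iota_\pm^*d\tau=\pm d(g-x^2)$.
At a zero of $d\tau$ on $B$ we have $x=0$ and $dg(y)=0$, and also $y\neq p$ because $\psi(0)<0$.
Thus $(y,0)$ is a zero of $d(g-x^2)$ on $U\times\RR$, and so it lies in $O$.
The images of $\iota_\pm$ therefore cover the zeros of $d\tau$.
Apply parts (2) and (3) of Claim \ref{claim:local}.
\end{proof}

\subsection{Surgery on a mapping torus}
\begin{theorem}\label{thm:examples}
For every $n\geq5$ there is a closed connected $n$-manifold $N$ with $\pi_1(N)\cong R_\Delta$ such that:
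\begin{enumerate}
\item some closed one-form on $N$ is displaceable;
\item every closed one-form on $N$ has a zero.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:thickening} to $G$, $\varphi$ and the homomorphism $\pi_1(\Sigma_0)\to A\subset G$.
We obtain a closed $(n-1)$-manifold $V$ with $\pi_1(V)=G$, a diffeomorphism of $V$ inducing $\varphi$, and an embedding $\Sigma_0^\circ\times D^{n-4}\subset V$.
The boundary $\Sigma$ of the embedded piece has a tubular neighborhood $\Sigma\times\RR\subset V$, and the image of $\pi_1(\Sigma)$ in $G$ is $A$.

Let $N_0$ be the mapping torus obtained by gluing the ends of $V\times[-R^2-1,R^2+1]$, and let $\tau$ be the interval coordinate.
Then $d\tau$ is a closed form without zeros on $N_0$, and $\pi_1(N_0)\cong\Gamma$ by an isomorphism which is the identity on $G$.
Embed $\Sigma\times D_R$ in $N_0$ by $(z,s,x)\mapsto((z,x),\lambda(s))$.
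Let $N'$ be the complement of its interior, and define
\[
N=N'\cup_{\Sigma\times\partial D_R}B .
\]
The forms $d\tau$ on the two pieces fit together to give a closed form $\alpha$ on $N$.
Its zeros lie in the interior of $B$, so $\alpha$ is displaceable by Claims \ref{claim:block} and \ref{claim:local}(3).
This proves (1).

The manifold $N'$ is connected.
Gluing back $\Sigma\times D_R$ kills the class of $\partial D_R$ in $\pi_1(N')$.
Gluing in the simply connected block $B$ kills both this class and the image of $\pi_1(\Sigma)$.
By van Kampen's theorem and Claim \ref{claim:groups},
\[
\pi_1(N)\cong\Gamma/\ncl{A}\cong R_\Delta .
\]

Suppose that $N$ carries a closed form without zeros.
Having no zeros is an open condition, and the vertices of $\Delta$ form a basis of $H_1(N;\ZZ)$.
After perturbing and rescaling, we may assume that the form represents a primitive integral class $\chi$ which is nonzero on every vertex.
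Integrating it gives a fibration $N\to S^1$ whose fiber is a closed connected manifold with fundamental group $\ker\chi$.
So $\ker\chi$ is finitely presented.
As $\pi_1(\Delta)=A$ is nontrivial, this contradicts Theorem \ref{thm:bb} and proves (2).
\end{proof}

\begin{remark}
The form $d(g-x^2)$ of Proposition \ref{prop:toy} is not removable.
If it were, we could choose $O$ to contain the support of the removing function, and the construction above would give a closed form without zeros on $N$.
So the handles of the toy model do cancel only in the cotangent bundle.
\end{remark}

\appendix

\section{A Hurewicz theorem with energy loss}\label{app:hurewicz}
\subsection{Compression of disks}
\begin{lemma}\label{lem:hurewicz}
Let $X$ be a simply connected CW complex, and let $(X_c)_{c\in\RR}$ be a decreasing family of subcomplexes such that each pair $(X,X_c)$ is $2$-connected.
Suppose that for some $E\geq0$ all of the maps $H_\bullet(X,X_{c+E})\to H_\bullet(X,X_c)$ vanish.
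Then for each $j\geq 2$ there is $E_j\geq 0$ with the following property.
For all $c$ and all $i\leq j$, every map $(D^i,\partial D^i)\to(X,X_{c+E_j})$ is homotopic relative to the boundary to a map into $X_c$.
\end{lemma}
\begin{proof}
We may take $E_2=0$.
Suppose that $E_j$ has been found, fix $c$, and put $c'=c+(j+1)E_j$.
Let $Z$ be the union of $X_{c'}$ and the $j$-skeleton of $X$.
For $i=0,\dots,j$ in turn, deform the $i$-cells outside $X_{c'}$ into $X_{c'-(i+1)E_j}$.
This is possible because their boundaries have already been deformed into $X_{c'-iE_j}$.
By the homotopy extension property, we obtain a homotopy relative to $X_{c'}$ from $\id_X$ to a map $r$ with $r(Z)\subset X_c$.

The pair $(X,Z)$ is $j$-connected and $j\geq 2$, so $Z$ is simply connected.
The relative Hurewicz theorem gives $\pi_{j+1}(X,Z)\cong H_{j+1}(X,Z)$.
A map $u:(D^{j+1},\partial D^{j+1})\to(X,X_{c'+E})$ represents zero in $H_{j+1}(X,X_{c'})$, hence in $H_{j+1}(X,Z)$.
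It is therefore homotopic relative to the boundary to a map $u'$ into $Z$.
In turn $u'$ is homotopic relative to the boundary to $r\circ u'$, which maps into $X_c$.
So we may take $E_{j+1}=(j+1)E_j+E$.
\end{proof}

\section{Realizing automorphisms by diffeomorphisms}\label{app:thickening}
\subsection{Thickenings of presentations}
\begin{lemma}\label{lem:thickening}
Let $n\geq5$, let $\varphi$ be an automorphism of a finitely presented group $G$, and let $\theta:\pi_1(\Sigma_0)\to G$ be a homomorphism.
There are a closed connected $(n-1)$-manifold $V$ with $\pi_1(V)=G$, a diffeomorphism of $V$ inducing $\varphi$ up to an inner automorphism, and an embedding $\Sigma_0^\circ\times D^{n-4}\subset V$ inducing $\theta$.
\end{lemma}
\begin{proof}
A \emph{thickening} of a finite presentation is a spin $n$-manifold built from one $0$-handle, a $1$-handle for each generator, and a $2$-handle for each relator, attached along a loop representing that relator.

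\emph{Uniqueness.}
Two thickenings of one presentation are diffeomorphic by a map which matches the generators.
Indeed, their orientable $1$-handlebodies are diffeomorphic.
Twisting a $1$-handle by the generator of $\pi_1SO(n-1)$ changes the spin structure along that handle and acts trivially on $\pi_1$, so we may match the spin structures.
The attaching circles lie in a manifold of dimension $n-1\geq4$, where homotopic links are isotopic.
Each circle has two framings, since $\pi_1SO(n-2)=\ZZ/2$, and the spin structure extends for exactly one of them.

\emph{Moves.}
Adding a generator $x$ and a relator $xw^{-1}$, where $w$ is a word in the old generators, introduces a cancelling pair of handles.
Multiplying a relator by a conjugate of another relator, or of its inverse, is a handle slide.
Neither move changes the thickening.

Let $\langle x\mid r\rangle$ be a presentation of $G$ with $a$ generators and $b$ relators.
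Let $\langle x'\mid r'\rangle$ be a second copy, regarded as a presentation of $G$ by setting $x_i'=\varphi(x_i)$.
Choose words with $x_i'=w_i(x)$ and $x_i=w_i'(x')$ in $G$.
Add $a+b$ empty relators to $\langle x\mid r\rangle$, and then add the generators $x_i'$ with the relators $x_i'w_i^{-1}$.
The $a+b$ words $r'$ and $x_i(w_i')^{-1}$ are consequences of the relators now present, so handle slides turn the empty relators into these words.
We arrive at
\[
\big\langle x,x'\;\big|\;r,\ r',\ x_i'w_i^{-1},\ x_i(w_i')^{-1}\big\rangle .
\]
By symmetry we reach the same presentation from $\langle x'\mid r'\rangle$ with $a+b$ empty relators added.
So the thickening $Z$ of $\langle x\mid r\rangle$ with $a+b$ empty relators has a self-diffeomorphism inducing $\varphi$.

\emph{The embedding.}
The manifold $\Sigma_0^\circ$ is spin, and it has a handle decomposition with one $0$-handle and no $3$-handles.
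Thus $\Sigma_0^\circ\times D^{n-3}$ is a thickening of a presentation of $\pi_1(\Sigma_0)$.
Take for $\langle x\mid r\rangle$ the union of this presentation, a presentation of $G$, and relators expressing $\theta$.
Then $Z$ is obtained from $\Sigma_0^\circ\times D^{n-3}$ by attaching handles.
Let $D^{n-4}$ be a hemisphere of $\partial D^{n-3}$.
The complement of $\Sigma_0^\circ\times D^{n-4}$ in the boundary contains a parallel copy of $\Sigma_0^\circ$, which carries the whole fundamental group.
So all of the handles can be attached in this complement.

Put $V=\partial Z$.
It contains $\Sigma_0^\circ\times D^{n-4}$ and inherits the diffeomorphism.
Finally, $Z$ is built from a collar of $V$ by attaching handles of index at least $n-2\geq3$, so $V$ is connected and $\pi_1(V)=\pi_1(Z)=G$.
\end{proof}

\end{document}
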